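\documentclass{amsart}
\usepackage{amssymb,amsmath,parskip}
\usepackage{hyperref}

\newcommand{\PP}{{\bf P}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Qb}{\overline{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\CC}{{\bf C}}
\newcommand{\FF}{{\bf F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Gal}{\mathop{\rm Gal}\nolimits}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\NS}{\mathop{\rm NS}\nolimits}
\newcommand{\SO}{\mathop{\rm SO}\nolimits}
\def\MoW{Mordell--Weil}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Elliptic curves of rank at least $20$ over $\Q(t)$]
{Elliptic curves over $\Q(t)$ with \MoW\ rank at least~$20$}
\author{Claude}
\date{Autonomous unpublished manuscript}


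\begin{abstract}
Elkies obtained an elliptic curve of rank at least~$18$ over $\Q(t)$ from
a quadratic base change of an elliptic K3 surface. We prove that there are
infinitely many inequivalent elliptic curves of rank at least~$20$
over~$\Q(t)$. They come from K3 surfaces with an automorphism of order~$3$,
which forces five independent quadratic sections to split over the same
double cover of the base. It follows that $\gg H^{1/24}$ elliptic curves
over~$\Q$ of height at most~$H$ have rank at least~$20$; this is the exponent
predicted by Park, Poonen, Voight and Wood. A second base change, to an
elliptic curve of positive rank, gives rank at least~$21$.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

In \cite[Theorem~3]{E26} Elkies proves two records that he had announced
in 2006 (see \cite{E07}): there is a nonconstant elliptic curve of rank at
least~$18$ over~$\Q(t)$, and there is one of rank at least~$19$ over the
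function field of an elliptic curve with infinitely many rational points.
Our main result raises the record over $\Q(t)$ by two.

\begin{theorem}
\label{thm:20}
There are infinitely many elliptic curves over $\Q(t)$ with nonconstant
$j$-invariant and rank at least~$20$, no two of which become isomorphic
over $\Qb(t)$ after a fractional linear change of~$t$.
Each is a quadratic base change of an elliptic K3 surface over~$\Q$, and
each has rank at least~$22$ over $k(t)$ for some field $k$ with $[k:\Q]\le2$.
\end{theorem}

Every elliptic curve over $\Q$ has a unique equation $y^2=x^3+ax+b$ with
$a,b\in\Z$ such that no prime satisfies both $p^4\mid a$ and $p^6\mid b$.
Its {\em height} is $\max(4|a|^3,27b^2)$.

\begin{theorem}
\label{thm:count}
There is $c>0$ such that, for all large $H$, at least $cH^{1/24}$ elliptic
curves over $\Q$ of height at most $H$ have rank at least~$20$.
\end{theorem}

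\begin{theorem}
\label{thm:21}
The curves of Theorem~\ref{thm:20} can be chosen so that each has the
following properties.
\\
a) It has a quadratic base change of rank at least $21$ over $\Q(E_0)$,
where $E_0/\Q$ is an elliptic curve of positive rank.
\\
b) It has infinitely many rational fibers, with distinct $j$-invariants,
of rank at least~$21$ over $\Q$ and at least $23$ over~$k$.
\end{theorem}

Before Elkies's work the record over $\Q(t)$ was $14$, due to
Kihara~\cite{Ki}, who built on constructions of Mestre and Nagao.
We know of no published improvement on~$18$.
The model of Park, Poonen, Voight and Wood \cite{PPVW} predicts that
$H^{(21-r)/24+o(1)}$ curves of height at most $H$ have rank at least $r$ for
$1\le r\le20$, that at most $H^{o(1)}$ have rank at least $21$, and that only
finitely many have larger rank. Theorem~\ref{thm:count} proves the lower bound
in this prediction for $r=20$. A curve of rank $21$ over $\Q(t)$ with
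nonconstant $j$-invariant would refute the model. We have not found one,
but see the remark that ends Section~\ref{s:20}.

The framework is Elkies's \cite{E07,E08,E26}. One chooses a lattice without
roots, realizes it as a \MoW\ lattice by means of a non-CM point on a Shimura
curve, and then adjoins rational quadratic sections, using odd intersection
numbers to find rational points on the new base. In \cite{E26} each quadratic
base change contributes one section. We start from a K3 surface that is only
required to have rank $15$ over $\Q(t)$, but that has an automorphism $\sigma$
acting on the base with order~$3$. A $\sigma$-invariant rational quadratic
section can only be branched over the two fixed points of $\sigma$, and so one
base change will contribute five sections.
The Coxeter--Todd lattice enters because it is the coinvariant lattice of a
symplectic automorphism of order~$3$, by a theorem of Garbagnati and
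Sarti~\cite{GS}. Automorphisms acting on the base of a K3 fibration are studied
in~\cite{Ga}, and cyclic base changes were used by Kuwata \cite{Ku} to obtain
high ranks over~$\Qb(t)$.

Our proof uses the Torelli theorem and does not produce Weierstrass equations.
Apart from one entry in Cremona's tables, its numerical input is a $5\times5$
Gram matrix and two class numbers, and it can be checked by hand.

In Section~\ref{s:X} we construct the K3 surfaces. They are parametrized by an
elliptic curve of rank $1$ that is a quotient of the Shimura curve of
discriminant~$930$. In Section~\ref{s:20} we prove Theorems~\ref{thm:20}
and~\ref{thm:count}. In Section~\ref{s:21} we prove Theorem~\ref{thm:21};
having no equation for $E_0$, we show that it has positive rank by
specializing to a CM point.

\section{Elliptic K3 surfaces over $\Q$ with an automorphism of order~$3$}
\label{s:X}

In a positive definite lattice we write $(x,y)$ for the inner product and
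call $|x|^2=(x,x)$ the norm of~$x$. A {\em root} is a vector of norm~$2$.
Intersection numbers are written with a dot.

\subsection{The \MoW\ lattice.}
\label{ss:W}
Let $K$ be the even lattice with basis $e_1,\dots,e_5$ and Gram matrix
(in GP/PARI syntax)
\begin{verbatim}
      {[ 4, 2, 1, 1, 2;
         2, 4, 0, 2, 2;
         1, 0, 4, 2, 2;
         1, 2, 2, 6, 3;
         2, 2, 2, 3, 6 ]}
\end{verbatim}
The span of $e_1,e_2,e_3$ has determinant $44$, and has no roots because
\[
|xe_1+ye_2+ze_3|^2=(x+2y)^2+(3x^2+2xz+4z^2).
\]
The projections of $e_4,e_5$ to the orthogonal complement of this span have
Gram matrix
$\frac1{11}\bigl(\begin{smallmatrix}43&12\\12&43\end{smallmatrix}\bigr)$,
with minimum $43/11>2$. Hence $K$ is positive definite, has no roots, and has
determinant $620$. We shall also use that
\be
\label{eq:277}
\hbox{the span of $e_1,e_3,e_4,e_5$ has determinant $277$.}
\ee
Since $277$ is prime to $620$, the group $K^*/K$ is cyclic.
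Put $y_0=e_1-e_3-e_4$, a vector of norm~$14$.

Let $\omega$ be a primitive cube root of unity and $\theta=\omega-\bar\omega$.
The Coxeter--Todd lattice $\Lambda$ is a free $\Z[\omega]$-module of rank $6$
with a positive definite Hermitian form $\langle\;,\;\rangle$, linear in the
first variable, of determinant $1$ and minimum~$2$ \cite{CS}.
(Take the vectors of $\Z[\omega]^6$ that reduce mod $2$ to words of the
hexacode, with half the standard form.) It contains vectors $r,b$ with
$\langle r,r\rangle=\langle b,b\rangle=2$ and $\langle r,b\rangle=0$.
With the inner product $2\mathop{\rm Re}\langle\;,\;\rangle$ it is an even
lattice of rank $12$, determinant $3^6$ and minimal norm~$4$.

The form $\langle\;,\;\rangle$ reduces to a symmetric form of determinant $1$
on $\Lambda/\theta\Lambda\cong\FF_3^6$. In this space $r^\perp$ has dimension
$5$ and determinant $2\equiv620\bmod3$, so there is an isometry
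$\phi:K/3K\to r^\perp$. By Witt's theorem we may assume that $\phi(y_0)$ is
the class of~$b$. Define
\be
\label{eq:W}
W=\{[x,y]\in\Lambda\oplus K: x\bmod\theta\Lambda=\phi(y)\},\qquad
\bigl|[x,y]\bigr|^2=\tfrac13\bigl(|x|^2+|y|^2\bigr).
\ee
For $[x,y]\in W$ we have $\langle x,r\rangle\in\theta\Z[\omega]$. Therefore
\[
\sigma[x,y]=[\omega x,y],\qquad \rho[x,y]=[x-\langle x,r\rangle r,\,y]
\]
define commuting isometries of $W$, of orders $3$ and~$2$. The fixed lattice
$W^\rho$ has rank~$15$. The fixed lattice $W^\sigma$ consists of the vectors
$[0,3y]$ with $y\in K$, so its minimal norm is~$12$. The vector
$u=[b,y_0]$ lies in $W^\rho$ and has norm~$6$.

\begin{lemma}
\label{lem:W}
$W$ is an even lattice of rank $17$ without roots, and $W^*/W$ is cyclic of
order~$1860$. On this group $\sigma$ acts trivially, while $\rho$ acts as $-1$
on the $3$-part and as $+1$ on the part prime to~$3$.
\end{lemma}

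{\em Proof}\/: For $[x,y]\in W$ we have $\langle x,x\rangle\equiv|y|^2\bmod3$,
so $6$ divides $|x|^2+|y|^2$. Thus $W$ is even. If $x$ and $y$ are both
nonzero then $|x|^2+|y|^2\ge8$. If only one is nonzero then it lies in
$\theta\Lambda$ or $3K$, and has norm at least~$12$. So $W$ has no roots.
Its index in $\Lambda\oplus K$ is $3^6$, whence
$\det W=3^{12}\cdot3^6\cdot620/3^{17}=1860$.

For $p\ne3$ we have $W\otimes\Z_p=(\Lambda\oplus K)\otimes\Z_p$ with the first
summand unimodular. So the $p$-part of $W^*/W$ is that of $K^*/K$, and
$\sigma$ and $\rho$ fix it. The $3$-part has order $3$ and is generated by
$[r,0]$, which lies in $W^*$ because the elements of $\theta\Z[\omega]$ have
trace divisible by~$3$. Finally $\rho[r,0]=-[r,0]$ and
$\sigma[r,0]-[r,0]\in W$. \qed

\subsection{The moduli curve.}
\label{ss:M}
Let $U=\Z f\oplus\Z g$ with $f\cdot f=g\cdot g=0$ and $f\cdot g=1$, and put
$N=U\oplus W(-1)$. We extend $\sigma$ and $\rho$ by the identity on~$U$.
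Since $N$ has signature $(1,18)$ and $N^*/N$ is cyclic, it has a primitive
embedding in the K3 lattice, unique up to isometry
\cite[Theorem~1.14.4]{Ni}. The orthogonal complement $T$ has signature $(2,1)$
and the same discriminant form as~$W$.

\begin{lemma}
\label{lem:T}
The even Clifford ring $\OO$ of $T$ is a maximal order in the quaternion
algebra $B/\Q$ of discriminant $930=2\cdot3\cdot5\cdot31$.
\end{lemma}

{\em Proof}\/: The order $\OO$ has reduced discriminant $|\det T|/2=930$,
and $B=\OO\otimes\Q$ ramifies exactly where $T$ is anisotropic
\cite[Chapter~22]{Vo}. As $B$ is indefinite and ramifies at an even number of
places, it suffices to show that $T$ is anisotropic over $\Q_p$ for
$p=2,5,31$.

An even unimodular $\Z_p$-lattice of rank divisible by $4$ is hyperbolic if
and only if its determinant is a square. So $E_8$ and $\Lambda$ are hyperbolic
over~$\Z_p$. The lattices $T\oplus E_8^2$ and $W\oplus U$ have the same
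signature and discriminant form, hence the same genus
\cite[Corollary~1.9.4]{Ni}. Thus over $\Q_p$ the form $T$ is Witt equivalent
to a multiple of~$K$. Now $277$ is a nonsquare unit of~$\Z_p$.
By~(\ref{eq:277}), the form $|y|^2/2$ on $K\otimes\Z_p$ is therefore the sum
of a hyperbolic plane, the norm form of the unramified quadratic extension,
and a unary form whose coefficient has valuation~$1$. The last two summands
make up an anisotropic ternary form. \qed

Let $\VV/\Q$ be the canonical model of the Shimura curve of discriminant
$930$, with its Atkin--Lehner involutions $w_m$ ($m\mid930$). Put
\[
\MM=\VV/\langle w_{930}\rangle,\qquad E_1=\VV/\langle w_3,w_{930}\rangle.
\]
We use the following standard facts. For the first three, due to Eichler, Ogg
and Ribet, see \cite[\S\S2.1--2.2]{PS}; for the last, due to Shimura and
Jordan, see \cite[Appendix]{GR}.
\begin{enumerate}
\item[(S1)] Since $5$ splits in $\Q(i)$ and $31$ splits in $\Q(\omega)$, the
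curve $\VV$ has no elliptic points, and its genus is $1+\varphi(930)/12=21$.
\item[(S2)] For even $m>2$ the involution $w_m$ has
$h(-4m)\prod_{p\mid930/m}\bigl(1-(\frac{-4m}p)\bigr)$ fixed points, all with
CM by $\Z[\sqrt{-m}\,]$. Since $\Q(\omega)$ does not embed in $B$, the
involution $w_3$ has none.
\item[(S3)] The Jacobian of $\VV$ is $\Q$-isogenous to the new part of
$J_0(930)$, and $w_m$ acts as $a_m$ on the factor belonging to a newform
$\sum a_nq^n$.
\item[(S4)] If $F$ is an imaginary quadratic field of class number $1$ in
which $2,3,5,31$ are inert, then $\VV$ has $2^4$ points with CM by the maximal
order of~$F$. They are defined over $F$, and complex conjugation acts on them
as~$w_{930}$.
\end{enumerate}
Fact (S4) applies to $\Q(\sqrt{-67})$ and $\Q(\sqrt{-163})$, and gives $16$
rational CM points on~$\MM$. The Atkin--Lehner quotients of small genus are
enumerated by Padurariu and Saia \cite{PS}; we verify the one case we need.

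\begin{lemma}
\label{lem:E1}
$\MM$ has genus~$5$, and $E_1$ is an elliptic curve of positive rank over~$\Q$.
\end{lemma}

{\em Proof}\/: The reduced forms $ax^2+2\beta xy+cy^2$ of discriminant $-3720$
have either $\beta=0$ and $a\mid30$, or
\[
(a,|\beta|)=(7,1),\,(19,1),\,(11,4),\,(22,4),\,(14,6),\,(21,6),\,(23,6),\,(33,15).
\]
Those of discriminant $-1240$ have either $\beta=0$ and $a\mid10$, or
$(a,|\beta|)=(11,3)$, $(17,8)$. So $h(-3720)=24$ and $h(-1240)=8$, and
$w_{930}$, $w_{310}$, $w_3$ have $24$, $16$, $0$ fixed points.
By the Riemann--Hurwitz formula $\MM$ has genus $5$ and $E_1$ has genus~$1$.
The curve $E_1$ has rational points because $\MM$ does.

The curve 930h1 of \cite{Cr} is
\[
y^2+xy+y=x^3+467x-1432.
\]
It has rank $1$, the point $(4,20)$ being of infinite order, and
$(a_2,a_3,a_5,a_{31})=(-1,1,1,-1)$. Thus $a_3=a_{930}=1$, and by (S3) this
curve is $\Q$-isogenous to~$E_1$. \qed

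A {\em marked surface} is a complex K3 surface $X$ with a primitive embedding
$\mu:N\to\NS(X)$. We call two marked surfaces equivalent if an isomorphism of
the surfaces matches the markings up to sign and reflections in $(-2)$-classes.
By the Torelli theorem, this says that the markings are matched by a Hodge
isometry of the second cohomology groups. (We refer to \cite{Hu} for the
general theory of K3 surfaces.) The next statement is an instance of the
correspondence used by Elkies in \cite{E08}. We include a proof because the
structure over $\Q$ is essential for us.

\begin{prop}
\label{prop:M}
The equivalence classes of marked surfaces are in bijection with $\MM(\CC)$,
compatibly with the action of $\Aut(\CC)$. The map $(X,\mu)\mapsto(X,\mu\rho)$
corresponds to~$w_3$. At a non-CM point, $\NS(X)=\mu(N)$.
\end{prop}

{\em Proof}\/: By the Torelli theorem and the surjectivity of the period map,
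the classes are the points of $\Gamma\backslash\Omega$, where
$\Omega\cong\CC\setminus{\bf R}$ is the period domain of $T$ and $\Gamma$ is
the group of isometries of $T$ acting trivially on $T^*/T$ (compare
\cite{Do}). As $-1$ acts trivially on $\Omega$, we may replace $\Gamma$ by the
group of elements of $\SO(T)$ acting as $\pm1$ on $T^*/T$. The group $\SO(T)$
is the normalizer of $\OO$ in $B^\times$ modulo $\Q^\times$, acting by
conjugation on the trace zero subspace of~$B$.

For $p\mid930$ write $B\otimes\Q_p=L\oplus L\Pi$ with $L/\Q_p$ unramified and
$\Pi^2=p$. The $p$-part of $T^*/T$ is isomorphic to $\Z_p/2p\Z_p$ and is
generated by an element $v\in L$ of trace zero. The conjugate of $v$ by
$\alpha+\beta\Pi$ has $L$-component
\[
\frac{\alpha\bar\alpha+p\beta\bar\beta}{\alpha\bar\alpha-p\beta\bar\beta}\;v.
\]
The multiplier is $1\bmod2p$ for a unit and $-1\bmod2p$ for a uniformizer.
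So $\OO^\times$ acts trivially on $T^*/T$, and an element representing $w_m$
acts as $-1$ on the $p$-part exactly when $p\mid m$.
Hence $\Gamma\backslash\Omega=\MM(\CC)$, and by Lemma~\ref{lem:W} the change of
marking by $\rho$ is~$w_3$. The Picard number is $20$ exactly at the CM
points. At such a point the even Clifford ring of the transcendental lattice
$T_X\subset T$ is the optimally embedded CM order, which therefore has
discriminant $-\det T_X$.

It remains to compare the two actions of $\gamma\in\Aut(\CC)$.
For $h\in N$, the marked surfaces with $\mu(h)$ ample have a coarse moduli
space over $\Q$. The period map identifies its complexification with a Zariski
open subset of $\MM_\CC$, and these subsets cover~$\MM_\CC$. So
$(X,\mu)\mapsto(X^\gamma,\mu^\gamma)$ differs from the action of $\gamma$ on
$\MM(\CC)$ by an automorphism of the curve~$\MM_\CC$.

Let $(X,\mu)$ be one of the $16$ rational CM points found above. Then $T_X$
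and $T_{X^\gamma}$ have the same determinant $p\in\{67,163\}$. There is only
one positive even binary lattice of determinant $p$, and it has an
orientation-reversing automorphism. So there is a Hodge isometry
$T_X\to T_{X^\gamma}$. A discriminant form of prime order has no isometries
but $\pm1$. Hence, after a change of sign if necessary, this isometry glues
with $\gamma:\NS(X)\to\NS(X^\gamma)$, and $(X^\gamma,\mu^\gamma)$ is equivalent
to $(X,\mu)$. Our automorphism of $\MM_\CC$ thus fixes $16$ points. A
nontrivial automorphism of a curve of genus $5$ fixes at most $12$, so it is
the identity. \qed

\subsection{The elliptic fibration.}
\label{ss:fib}
For $P,\tau\in W$ with $|\tau|^2\equiv2\bmod4$, define classes in $N$ by
\[
s_P=g+\frac{|P|^2-2}2f+P,\qquad D_\tau=2g+\frac{|\tau|^2-2}4f+\tau.
\]
These are the $(-2)$-classes whose intersection with $f$ is $1$ and $2$
respectively. They satisfy
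\be
\label{eq:int}
s_P\cdot s_Q=\frac{|P-Q|^2}2-2,\quad
s_P\cdot D_\tau=\frac{|\tau-2P|^2-10}4,\quad
D_\tau\cdot D_{\tau'}=\frac{|\tau-\tau'|^2}2-2.
\ee

\begin{lemma}
\label{lem:irr}
On an elliptic K3 surface with fiber class $f$, let $D$ be a $(-2)$-class
with $D\cdot f\in\{1,2\}$ that is nonnegative on every fiber component.
Then either $D$ is the class of a smooth rational curve, or $D\cdot f=2$ and
$D\cdot S<0$ for some section~$S$.
\end{lemma}

{\em Proof}\/: By Riemann--Roch $D$ is effective. It has a component $S$ with
$D\cdot S<0$, which is a smooth rational curve not contained in a fiber.
If $S\cdot f<D\cdot f$ we are in the second case. Otherwise $V=D-S$ is
effective and supported in fibers, and $S\cdot S=D\cdot D$ gives
$V\cdot V=2D\cdot V\ge0$. So $V$ is a multiple of $f$ with $D\cdot V=0$,
that is, $V=0$. \qed

Let $(X,\mu)$ correspond to a non-CM point, and identify $\NS(X)$ with~$N$.
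After changing $\mu$ by a sign and reflections, $f$ is nef and so is the fiber
class of an elliptic fibration. All fibers are irreducible because $W$ has no
roots. By Lemma~\ref{lem:irr} each $s_P$ is the class of a section. With $s_0$
as zero section, $P\mapsto s_P$ identifies $W$ with the \MoW\ group. The class
$h=3f+s_0$ is ample and is fixed by $\sigma$ and~$\rho$.

By Lemma~\ref{lem:W}, $\sigma$ extends by the identity on $T$ to a Hodge
isometry of $H^2(X,\Z)$. Since it fixes $h$, it is induced by an automorphism
of $X$, again called~$\sigma$. This automorphism acts on the base with
order~$3$: otherwise it would be a nontrivial automorphism of the generic
fiber fixing the infinite group~$W^\sigma$.

The $j$-invariant is not constant. If it were, all singular fibers would have
type~II, so that $j=0$ and the \MoW\ group would be a $\Z[\omega]$-module;
but its rank is odd.

\begin{theorem}
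\label{thm:X}
Suppose that the non-CM point $(X,\mu)$ lies over a point of $E_1(\Q)$.
Then $X$ has a model over $\Q$ for which $\Gal(\Qb/\Q)$ acts on $N$ through
$\{1,\rho\}$. The fibration, its zero section and $\sigma$ are defined
over~$\Q$, and the base is $\PP^1_\Q$. The elliptic surfaces so obtained lie
in infinitely many isomorphism classes over~$\Qb$.
\end{theorem}

{\em Proof}\/: An automorphism of $X$ acts on $T$ as $\pm1$, because $T$ has
odd rank \cite[Corollary~3.3.5]{Hu}, and so acts on $N^*/N$ by the same sign.
By Lemma~\ref{lem:W}, an automorphism that acts on $N$ as $1$ or $\rho$ is
therefore trivial on $H^2(X,\Z)$, and is the identity.

We may take $X$ to be defined over~$\Qb$. For $\gamma\in\Gal(\Qb/\Q)$,
Proposition~\ref{prop:M} shows that $(X^\gamma,\mu^\gamma)$ is equivalent to
$(X,\mu)$ or to $(X,\mu\rho)$. As $h$ is ample for all three markings, there is
an isomorphism $X^\gamma\to X$ carrying $\mu^\gamma$ to $\mu$ or to $\mu\rho$.
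It is unique by the first paragraph. These isomorphisms thus satisfy the
cocycle condition, and the projective surface $X$ descends to $\Q$ with the
stated action on~$N$.

The classes $f$, $s_0$, $s_u$ are Galois invariant, so the fibration and these
two sections are defined over~$\Q$. Since $s_0\cdot s_u=1$, the base has a
rational point. The isometry $\sigma$ commutes with $\rho$, so the automorphism
$\sigma$ and its Galois conjugates act in the same way on~$N$. By the first
paragraph they are equal.

The set $E_1(\Q)$ is infinite, and only finitely many of its points are CM,
because the degree of a CM point tends to infinity with its discriminant.
Each elliptic surface accounts for only finitely many points of $\MM$, since
$W$ has finitely many isometries. This gives the last assertion. \qed

\section{A quadratic base change that adds five to the rank}
\label{s:20}

Let $t:X\to\PP^1$ be as in Theorem~\ref{thm:X}, with generic fiber
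$\EE/\Q(t)$. Then $\EE(\Q(t))$ contains $W^\rho$, of rank $15$, and
$\EE(k(t))=W$ for a field $k$ of degree at most~$2$. The automorphism $\sigma$
of $\PP^1_\Q$ has order $3$, so its fixed points are the roots of a binary
quadratic form $q$ over $\Q$ with splitting field~$\Q(\omega)$.

When $D_\tau$ is the class of a smooth rational curve, we call this
curve~$C_\tau$. In the terminology of \cite{E26} it is a rational quadratic
section. It is defined over $\Q$ if $\rho\tau=\tau$, and it then gives a point
of $\EE$ over the quadratic extension $\Q(C_\tau)$ of~$\Q(t)$. The trace of
this point is $\tau$, because $D_\tau\equiv s_0+s_\tau\bmod f$.

\begin{lemma}
\label{lem:inv}
If $\tau\in W^\sigma$ and $|\tau|^2\equiv2\bmod4$, then $C_\tau$ exists, is
defined over~$\Q$, and is branched over the two fixed points of~$\sigma$.
\end{lemma}

{\em Proof}\/: Suppose that $D_\tau\cdot s_P<0$. The same then holds for
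$\sigma P$ and $\sigma^2P$, so an effective divisor in the class $D_\tau$
contains all three sections. As $D_\tau\cdot f=2$, we get $\sigma P=P$. By
(\ref{eq:int}), $\tau-2P$ is then a nonzero vector of $W^\sigma$ of norm less
than $10$, which is impossible. So $C_\tau$ exists by Lemma~\ref{lem:irr}. It
is defined over $\Q$ because $W^\sigma\subset W^\rho$. It is preserved by
$\sigma$, which permutes its two branch points and, having order~$3$, fixes
them. \qed

The vectors
\[
\kappa_1=e_4,\quad\kappa_2=e_5,\quad\kappa_3=e_4-e_3,\quad
\kappa_4=e_5-e_1,\quad\kappa_5=e_2-e_4
\]
form a basis of $K$. They all have norm $6$, and
\be
\label{eq:tree}
(\kappa_1,\kappa_2)=3,\quad(\kappa_2,\kappa_3)=1,\quad
(\kappa_3,\kappa_4)=1,\quad(\kappa_2,\kappa_5)=-1.
\ee
The vectors $\tau_i=[0,3\kappa_i]$ have norm $18$ and form a basis of the
primitive sublattice $W^\sigma$, so they are independent in $W/2W$.
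Write $C_i=C_{\tau_i}$.

\begin{lemma}
\label{lem:same}
The five double covers $C_i\to\PP^1$ are isomorphic over~$\Q$, and
$C_i\cong\PP^1_\Q$.
\end{lemma}

{\em Proof}\/: By Lemma~\ref{lem:inv} the cover $C_i$ has an equation
$v^2=d_iq$ with $d_i\in\Q^\times$. By~(\ref{eq:int}) we have
$C_i\cdot C_j=16-3(\kappa_i,\kappa_j)$, which is odd for the four pairs
in~(\ref{eq:tree}). For such a pair, $C_i\cap C_j$ contains a closed point $z$
of odd degree. Its residue field $\Q(z)$ does not contain $\omega$, so
$q(t(z))\ne0$. Both $d_iq(t(z))$ and $d_jq(t(z))$ are squares in $\Q(z)$.
Hence $d_i/d_j$ is a square in a field of odd degree, and so is a square
in~$\Q$. The four pairs connect all five indices. Finally, a curve of genus $0$
with a point of odd degree is~$\PP^1$. \qed

\begin{lemma}
\label{lem:ind}
Let $F/\Qb(t)$ be a quadratic extension with involution $\iota$, and let
$P_1,\dots,P_n\in\EE(F)$ have traces that are independent in $W/2W$.
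Then the points $P_i-\iota P_i$ are linearly independent.
\end{lemma}

{\em Proof}\/: Otherwise there are coprime integers $n_i$ such that
$P=\sum n_iP_i$ has $P-\iota P$ of finite order~$m$. The group $W$ is
torsion-free, so the $2$-division cubic of $\EE$ is irreducible over $\Qb(t)$,
and therefore over~$F$. Thus $m$ is odd. The point $mP$ is fixed by $\iota$, so
it lies in $W$ and its trace lies in~$2W$. This forces every $n_i$ to be even,
a contradiction. \qed

{\em Proof of Theorem~\ref{thm:20}}\/: By Lemma~\ref{lem:same} we may identify
all the fields $\Q(C_i)$ with a single quadratic extension $\Q(s)$ of $\Q(t)$,
where $s$ is a coordinate on~$C_1$. The $C_i$ give points $P_i\in\EE(\Q(s))$
with traces~$\tau_i$. By Lemma~\ref{lem:ind} the five points $P_i-\iota P_i$
are independent. They are negated by $\iota$, whereas $W$ is fixed. So $\EE$
has rank at least $15+5$ over $\Q(s)$, and at least $17+5$ over~$k(s)$.

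The function $j(s)$ is nonconstant, so only finitely many involutions of the
$s$-line preserve it. It therefore determines $j(t)$ up to finitely many
possibilities and a change of coordinate. In turn $j(t)$ determines $X$
over~$\Qb$, since a nontrivial quadratic twist of $X$ has reducible fibers.
By Theorem~\ref{thm:X} we obtain infinitely many inequivalent curves. \qed

{\em Proof of Theorem~\ref{thm:count}}\/: Fix one of these curves. A
Weierstrass equation for the K3 surface $X$ has coefficients of degrees $8$ and
$12$. So the fiber at $s=m/n$ is
\[
y^2=x^3+a(m,n)x+b(m,n)
\]
for integral binary forms $a,b$ of degrees $16$ and $24$. Its height is
$O(\max(|m|,|n|)^{48})$, which is at most $H$ for $\gg H^{1/24}$ values of~$s$.
By Silverman's specialization theorem \cite[Theorem~C]{Si}, all but finitely
many of these fibers have rank at least~$20$. Each $j$-invariant occurs at most
$48$ times. \qed

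{\bf Remark.} A non-CM rational point on $\MM$ itself would give $k=\Q$, and
thus rank at least $22$ over~$\Q(t)$. But $\MM$ has genus $5$, and we know of
no such point. Passing from $\MM$ to $E_1$ costs the two sections negated
by~$\rho$. The lattice $K$ was chosen so that $\rho$ exists and the quotient
has genus~$1$.

\section{A second base change}
\label{s:21}

Put $\tau=\tau_5$, $C=C_5$ and $\tau'=\tau-u\in W^\rho$. We have
$(\tau,u)=(\kappa_5,y_0)=7$, so
\[
|\tau'|^2=10,\qquad D_\tau\cdot D_{\tau'}=1.
\]
We shall see that $C'=C_{\tau'}$ exists. As in \cite[\S3]{E26}, we take for
$E_0$ the fiber product of $C$ and $C'$, on which $C\cap C'$ gives a rational
point. To obtain a divisor class of infinite order, we move in $\MM$ until
$C\cap C'$ reaches a fixed point of~$\sigma$.

\subsection{A surface of Picard number $20$.}
\label{ss:X0}
Define an even lattice $W_0=W\oplus\Z A$ by setting $|A|^2=2$ and letting
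$(A,[x,y])$ be the coefficient of $e_2$ in~$y$. Then $(A,\tau)=(A,\tau')=3$,
and $\sigma$ extends to an isometry fixing~$A$. The projection of $A$ to
$W\otimes\Q$ is $[0,3e_2^*]$, where the dual basis vector $e_2^*\in K^*$ has
norm $277/620$ by~(\ref{eq:277}). The component of $A$ orthogonal to $W$
therefore has norm
\[
\nu=2-\frac{831}{620}=\frac{409}{620}.
\]
So $W_0$ is positive definite, of determinant $1227=3\cdot409$.

\begin{lemma}
\label{lem:W0}
The only roots of $W_0$ are $\pm A$. The coset $\tau'+2W$ contains no vector
of norm less than $10$, and neither does the coset $\tau+2W_0^\sigma$.
\end{lemma}

{\em Proof}\/: Since $4\nu>2$, every root has the form $\pm([x,y]+A)$, where
\[
|x|^2+|y+3e_2^*|^2=3(2-\nu)=4+\tfrac{13}{620}.
\]
If $x\ne0$ then $|y+3e_2^*|^2=13/620$. This is impossible, because a nonzero
vector of $K^*$ pairs nontrivially with some $e_i$ and so has norm at
least~$1/6$. If $x=0$ then $[x,y]\in W^\sigma$ is a difference of two roots.
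Its norm is at most $8$, so it is zero.

All norms in the two cosets are $2\bmod4$. The vector $u'=\tau'-2A$ has
norm~$6$. If $P\in\tau'+2W$ had norm $6$, then $(P\pm u')/2$ would be nonzero
vectors of $W_0$ with norms adding up to~$6$. One of them would be $\pm A$,
giving $P=\pm\tau'$; but $\tau'$ has norm~$10$.

A vector of $\tau+2W_0^\sigma$ has the form $P+2nA$ with $0\ne P\in W^\sigma$.
Its norm is at least $12$ if $n=0$, and at least $16\nu>10$ if $|n|\ge2$. If
$n=\pm1$ then its norm is $2\bmod3$, hence $2\bmod12$; and it is not a
root. \qed

By (\ref{eq:int}) and Lemma~\ref{lem:irr}, it follows that $C'=C_{\tau'}$
exists at every non-CM point of~$\MM$.

The lattice $U\oplus W_0(-1)$ has cyclic discriminant group, so it embeds
primitively in the K3 lattice \cite[Corollary~1.12.3]{Ni} and is the
N\'eron--Severi lattice of a K3 surface~$X_0$. Thus $X_0$ is marked by~$N$.
The $(-2)$-classes orthogonal to $f$ are $\pm A+nf$. After a sign and
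reflections, we may therefore assume that $f$ is a fiber class, and that the
only reducible fiber has components $\Theta=A+2f$ and $f-\Theta$. These
conditions determine the ample cone and are preserved by~$\sigma$. As in
\S\ref{ss:fib}, $\sigma$ is then induced by an automorphism of $X_0$ acting on
the base with order~$3$.

\begin{lemma}
\label{lem:X0}
On $X_0$ the class $D_\tau$ contains a smooth rational curve $C_0$, and
$D_{\tau'}$ contains a connected sum $S+S'$ of two distinct sections. These two
divisors meet in a single point $z$, which is fixed by~$\sigma$. The sections
$S,S'$ do not meet in the fiber through~$z$.
\end{lemma}

{\em Proof}\/: Put $S=s_A$ and $S'=s_{\tau'-A}$, so that $S+S'=D_{\tau'}$.
The classes $S,S',D_\tau$ have intersection $0,1,1$ with $\Theta$, and
$1,0,1$ with $f-\Theta$. By Lemma~\ref{lem:irr}, $S$ and $S'$ are sections.
If a section $s_P$ had $D_\tau\cdot s_P<0$, then $P$ would lie in $W_0^\sigma$
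as in the proof of Lemma~\ref{lem:inv}, and $|\tau-2P|^2<10$ would contradict
Lemma~\ref{lem:W0}. So $C_0$ exists.

By (\ref{eq:int}) we have $S\cdot S'=1$, $C_0\cdot S=1$ and $C_0\cdot S'=0$.
Both $C_0$ and $S$ are preserved by $\sigma$, so their common point $z$ is
fixed. It does not lie on $S'$, and it is the only point of $S$ in its
fiber. \qed

\subsection{A point of infinite order.}
\label{ss:inf}
At a non-CM point of $\MM(\CC)$, choose the coordinate $t$ over $\CC$ so that
the fixed points of $\sigma$ are $0$ and~$\infty$. Then $C$ and $C'$ have
equations
\be
\label{eq:CC}
v^2=t,\qquad w^2=c_0+c_1t+c_2t^2,
\ee
with $c_1^2\ne4c_0c_2$. Let $t_1$ be the value of $t$ at $C\cap C'$, and let
$m=2\mathop{\rm lcm}(1,\dots,12)$. Call the point of $\MM$ {\em exceptional}
in the following two cases:
\begin{enumerate}
\item[(i)] $c_0=c_2=0$;
\item[(ii)] $c_0c_2\ne0$, $t_1\ne0,\infty$, and $c_0/t_1$ is the $x$-coordinate
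of an $m$-torsion point of
\be
\label{eq:J}
y^2=x(x^2+c_1x+c_0c_2).
\ee
\end{enumerate}
This does not depend on the coordinates: replacing $t$ by $1/t$ translates the
point in (ii) by the $2$-torsion point $(0,0)$.

\begin{prop}
\label{prop:exc}
Only finitely many points of $\MM$ are exceptional.
\end{prop}

{\em Proof}\/: The geometric generic marked surface, with its fibration and
with $\sigma$, $C$ and $C'$, spreads out over a curve dominating~$\MM$. On this
curve (i) and (ii) are constructible conditions. So it suffices to find a
nonempty analytic open subset of $\MM(\CC)$ without exceptional points.

Consider the local universal deformation of the marked surface $X_0$, over a
small disc $\Delta\subset\Omega$ with coordinate~$\lambda$. The automorphism
$\sigma$ acts trivially on $T$, so it extends to each member of the family.
The line bundles of classes $f$, $D_\tau$, $D_{\tau'}$ extend as well. On $X_0$
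they are represented by connected reduced curves, and so have no higher
cohomology. Their sections therefore extend. We obtain a map $t$ from the
family to $\PP^1$, and deformations of the divisors $C_0$ and $S+S'$. For
non-CM $\lambda$ these are the fibration and the curves $C,C'$ considered
above. Choose $t$ so that $\sigma$ fixes $0$ and $\infty$ for all $\lambda$,
and $t(z)=0$.

The deformation of $S+S'$ is finite and flat of degree $2$ over
$\PP^1\times\Delta$. So we may take the $c_i$ in (\ref{eq:CC}) to be
holomorphic in $\lambda$, and Lemma~\ref{lem:X0} gives $c_0(0)\ne0$. This
excludes (i) for small~$\lambda$. The same lemma shows that $t_1\to0$ as
$\lambda\to0$, and hence $c_0/t_1\to\infty$. On the other hand, the
$x$-coordinates of the nonzero $m$-torsion points of (\ref{eq:J}) stay bounded,
since they are roots of a monic polynomial whose coefficients are polynomials
in $c_1$ and~$c_0c_2$. This excludes (ii) for small~$\lambda$. \qed

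{\em Proof of Theorem~\ref{thm:21}}\/: We use only those surfaces of
Theorem~\ref{thm:X} that come from non-exceptional points; infinitely many
remain. The curve $C'$ is defined over $\Q$, and its branch locus differs from
that of $C$ because (i) fails. As $q$ is irreducible over $\Q$, the two branch
loci are disjoint. Thus $c_0c_2\ne0$, and $E_0=C\times_{\PP^1}C'$ is a smooth
curve of genus~$1$. The point $C\cap C'$ is rational, so it gives a point
$p\in E_0(\Q)$, and $t_1$ is not a fixed point of~$\sigma$.

Let $\iota$ be the involution of $E_0$ over~$C'$. Suppose that $E_0(\Q)$ is
finite. By Mazur's theorem \cite{Ma}, the class of $p-\iota p$ has order at
most~$12$. Over $\CC$, the map
\[
\pi(v,w)=(c_0/v^2,\;c_0w/v^3)
\]
takes $E_0$ to the curve (\ref{eq:J}), and $\pi\circ\iota=-\pi$. It sends the
class of $p-\iota p$ to $2\pi(p)$. So $\pi(p)$ is an $m$-torsion point with
$x$-coordinate $c_0/t_1$, and (ii) holds. This contradiction shows that $E_0$
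has positive rank.

The curve $C'$ gives a point of $\EE$ over $\Q(C')$ with trace $\tau'\notin2W$.
By Lemma~\ref{lem:ind}, the difference between this point and its conjugate has
infinite order. This difference is negated by the involution of $E_0$ over
$C$, so it is independent of the points found in Section~\ref{s:20}. Hence
$\EE$ has rank at least $21$ over $\Q(E_0)$ and at least $23$ over~$k(E_0)$.
This proves~(a). Since $j$ is nonconstant, (b) follows from
\cite[Theorem~C]{Si}. \qed

\end{document}
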